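\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bk}{\mathbf k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\SI}{\mathsf{SI}}
\newcommand{\VIC}{\mathsf{VIC}}
\newcommand{\Cat}{\mathsf C}
\newcommand{\U}{\mathfrak U}
\newcommand{\cN}{\mathcal N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bI}{\mathbf I}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}

\newtheorem{atheorem}{Theorem}
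\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Regularity and stable vanishing over finite linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a regularity theorem for $\SI$- and $\VIC$-modules over a finite field. With
coefficients of characteristic zero, a module generated in degree $\le d$ and related in degree
$\le r$ has its $i$th homology in degrees $\le i+r+2d-1$. The previous bound, due to
Miller--Wilson, is exponential in $i$. Regularity remains finite over every coefficient ring in
which the characteristic of the finite field is invertible. We also prove the conjecture of
Day--Putman that the congruence subgroups of $\Aut(F_n)$ are stably rationally acyclic. At prime
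level we show that $H_i$ vanishes for $n\ge 6i+3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Miller--Wilson \cite{MW} made the representation stability theorems of Putman--Sam \cite{PS}
effective in characteristic zero. They bounded the degrees of the syzygies of $\SI$- and
$\VIC$-modules, and deduced stable ranges for the homology of congruence subgroups. Both kinds of
bound grow exponentially with the homological degree. In this paper we obtain linear bounds for
the syzygies and for congruence subgroups of automorphism groups of free groups. For these groups
we also determine the stable homology.

\subsection{Stability for congruence subgroups}

For $\ell\ge2$, let $\Aut(F_n,\ell)$ be the kernel of the surjection
$\Aut(F_n)\to\GL_n^\pm(\Z/\ell)$ onto the matrices of determinant $\pm1$. For $p$ prime and
$i>1$, \cite[Theorem B]{MW} says that the sequence $\{H_i(\Aut(F_n,p);\Q)\}$ has generation
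degree at most $\frac{13}{2}3^{2i-3}-\frac12$. Day--Putman \cite{DP} conjectured that
$\Aut(F_n,\ell)$ has the same stable rational homology as $\Aut(F_n)$, which is trivial by a
theorem of Galatius \cite{Gal}; see also \cite[Section 1]{Put}. The conjecture was known for
$i=1$ by Satoh \cite{Sat} and for $i=2$ by \cite{DP}.

\begin{atheorem}\label{thmA}
Let $i\ge1$.
\begin{enumerate}
\item If $p$ is prime, then $H_i(\Aut(F_n,p);\Q)=0$ for $n\ge 6i+3$. In particular, this
sequence has generation degree $\le 6i+2$.
\item For every $\ell\ge2$, we have $H_i(\Aut(F_n,\ell);\Q)=0$ for all sufficiently large $n$.
\end{enumerate}
\end{atheorem}

We do not claim that the slope $6$ is optimal. We do not revisit the corresponding result
\cite[Theorem A]{MW} on mapping class groups. There Putman \cite{Put} computed the stable homology
in a quadratic range. A linear range follows from Gaifullin's algebraicity theorem for Torelli
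groups \cite{Gai} and Borel's stability theorem, by the argument in \cite[Section 1]{Put}.

\subsection{Bounding higher syzygies}

Let $\bk$ be a finite field of characteristic $p$. The category $\SI(\bk)$ consists of symplectic
$\bk$-vector spaces and isometric embeddings. The category $\VIC(\bk)$ consists of vector spaces
and linear injections with a chosen complement. For $\U\subseteq\bk^\times$, the variant
$\VIC^\U(\bk)$ has the same non-invertible morphisms, but only automorphisms with determinant in
$\U$. If $\Cat$ is one of these categories, a \emph{$\Cat$-module over $R$} is a functor $M$ from
$\Cat$ to $R$-modules. We write $M_n$ for its value on $\bk^{2n}$ in the case of $\SI$, and on
$\bk^n$ otherwise.

Let $H_0(M)$ be the quotient of $M$ by the images of all non-invertible morphisms, and let $H_i$
be the left derived functors of $H_0$. Put $\deg M=\sup\{n: M_n\neq0\}$ and
$t_i(M)=\deg H_i(M)$. Theorems C and D of \cite{MW} concern fields $R$ of characteristic zero. If
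$t_0(M),t_1(M)\le D$ and $i\ge2$, they give $t_i(M)\le3^{i-1}D$ for $\SI$ and
$t_i(M)\le3^{i-1}(D+\frac12)-\frac12$ for $\VIC^\U$. To our knowledge these bounds have not been
improved.

\begin{atheorem}\label{thmB}
Let $\Cat$ be $\SI(\bk)$ or $\VIC^\U(\bk)$, and let $M$ be a $\Cat$-module over a commutative
ring $R$. Suppose that $t_0(M)\le d$ and $t_1(M)\le r$, where $d\ge0$ and $r\ge1$. Let $i\ge1$.
\begin{enumerate}
\item If $R$ contains $\Q$, then $t_i(M)\le i+r+2d-1$.
\item If $p$ is invertible in $R$, then $t_i(M)\le i+r+d(2d+5)$.
\end{enumerate}
In both bounds $d$ may be replaced by $\min(d,r-1)$.
\end{atheorem}

Thus $3^{i-1}D$ becomes $i+3D-3$. No finite generation hypothesis is needed. The model for
Theorem~\ref{thmB} is the bound $i+r+d-1$ of Church--Ellenberg \cite{CE} for
$\mathsf{FI}$-modules. Gan--Li \cite{GL} extended that bound to finitely generated
$\mathsf{VI}$-modules in non-describing characteristic, using work of Nagpal \cite{Nag}.

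The term $2d$ enters as a bound on the \emph{weight} of $M$, in the sense of
Definition~\ref{def:standard}. This is a finer invariant than the weight used in \cite{MW}. In
terms of it, our bound is optimal.

\begin{atheorem}\label{thmC}
Let $\Cat$ be $\SI(\bk)$ or $\VIC(\bk)$, and suppose $R$ contains $\Q$. If $M$ has weight $\le w$
and $t_0(M),t_1(M)\le r$, then $t_i(M)\le i+r+w-1$ for all $i\ge1$.

For $\Cat=\VIC(\bk)$, $R=\Q$ and any $r>w\ge0$, there is such a module, generated in degree $w$,
for which equality holds for all $i\geq 2$. When $w=0$ the same is true for $\SI(\bk)$.
\end{atheorem}

So the coefficients of $i$ and $r$ in Theorem~\ref{thmB} cannot be lowered. For $\VIC$ in
characteristic zero, the best coefficient of $d$ lies between $1$ and $2$. We have not been able
to decide whether the Church--Ellenberg bound itself holds, or whether the dependence on $d$ in
part (2) can be made linear.

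\subsection{Homology with twisted coefficients}

For a representation $W$ of $\GL_n^\pm(\F_p)$ over $\Q$, the group $H_i(\Aut(F_n);W)$ is the
space of coinvariants of $H_i(\Aut(F_n,p);\Q)\otimes W$. Theorem~\ref{thmA} therefore has the
following consequence.

\begin{acorollary}
If $i\ge1$ and $n\ge6i+3$, then $H_i(\Aut(F_n);W)=0$ for every representation $W$ of
$\GL_n^\pm(\F_p)$ over a field of characteristic zero.
\end{acorollary}

This strengthens \cite[Theorem F]{MW}, where the range is exponential in $i$ and depends on the
coefficients.

\subsection{Outline}

Section~\ref{sec:alg} proves Theorems~\ref{thmB} and~\ref{thmC}. We follow the strategy used by
Nagpal \cite{Nag} and Gan--Li \cite{GL} for $\mathsf{VI}$, which rests on a shift functor defined
by unipotent coinvariants. The new difficulty is that the shift of an induced module is no longer
induced. We handle it by working with a larger class of modules, attached to degenerate forms.

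Section~\ref{sec:aut} proves Theorem~\ref{thmA}. It uses Section~\ref{sec:alg} only through
Lemma~\ref{lem:poset}. Stable vanishing comes from comparing two families of stabilization maps
that are related by a Fourier transform. Proving nilpotence on the first page of an equivariant
spectral sequence is an idea we take from Gaifullin \cite{Gai}. The linear range comes from a
cell attachment argument in the style of Galatius--Kupers--Randal-Williams \cite{GKRW} and
Miller--Patzt--Petersen--Randal-Williams \cite{MPPRW}.

\section{Algebraic results}\label{sec:alg}

In this section $p$ is invertible in $R$, and $\Cat$ is $\SI(\bk)$ or $\VIC(\bk)$ unless
$\VIC^\U$ is named. We put $\reg M=\sup_{i\ge1}(t_i(M)-i)$.

\subsection{Standard modules}

A \emph{space} is a finite-dimensional $\bk$-vector space $X$ with an alternating form $\omega$,
which may be degenerate. In the $\VIC$ case we also require a grading $X=X^+\oplus X^-$ by
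isotropic subspaces. In that case all subspaces, linear maps and chosen vectors are understood to
be homogeneous. An \emph{embedding} is an injective linear map that preserves the form.

In both cases $\Cat$ is equivalent to the category of nondegenerate spaces and embeddings. For
$\VIC$, the equivalence sends $V$ to $V\oplus V^*$. Let $V_n$ be the nondegenerate space of
dimension $2n$, which we say has \emph{rank} $n$, and let $G_n=\Aut(V_n)$. Put
\[\ind X=\tfrac12\dim(X/\Rad X),\qquad g(X)=\dim X-\ind X.\]
The space $X$ embeds in $V_n$ if and only if $g(X)\le n$. In that case $G_n$ is transitive on the
embeddings by Witt's theorem, and $\ind X^\perp=n-g(X)$.

\begin{definition}\label{def:standard}
For a space $X$ and an $R[\Aut X]$-module $E$, define $\Cat$-modules
\[P_X(V)=R[\Emb(X,V)],\qquad I(X,E)=P_X\otimes_{R[\Aut X]}E.\]
We call $I(X,E)$ \emph{standard}. A module has \emph{type $(w,\gamma)$} if it is a direct sum of
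standard modules with $\dim X\le w$ and $g(X)\le\gamma$. It is \emph{filtered of type
$(w,\gamma)$} if it has a finite filtration whose quotients have type $(w,\gamma)$. It has
\emph{weight $\le w$} if it is a quotient of a module of type $(w,\gamma)$ for some $\gamma$.
\end{definition}

The $R$-module $I(X,E)(V)$ is the direct sum of one copy of $E$ for each subspace $X'\subseteq V$
isomorphic to $X$. In particular $I(X,-)$ is exact. The standard modules with $X$ nondegenerate
are the induced modules of \cite{MW}. So a module generated in degree $\le d$ is a quotient of a
module of type $(2d,d)$. An element of a module is \emph{torsion} if some morphism kills it.

\subsection{Homology of standard modules}

The groups $H_*(M)(V)$ are computed by the bar complex, whose $k$th term is
\begin{equation}\label{eq:bar}
\bigoplus_{W_0\subsetneq\dots\subsetneq W_k=V}M(W_0),
\end{equation}
the sum being over chains of subobjects of $V$. Indeed, this complex is exact in $M$, has the
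correct $H_0$, and has no higher homology when $M$ is induced. The same holds for $\VIC^\U$, where
a proper nonzero subobject also carries an orientation.

Let $\cN(Z)$ be the poset of nonzero nondegenerate subspaces of a space $Z$. For $V$
nondegenerate, let $\cN^\circ(V)=\cN(V)\setminus\{V\}$. Versions of the next lemma are due to
Charney \cite{Cha} and van der Kallen--Looijenga \cite{KL}. We include a proof that covers both
cases.

\begin{lemma}\label{lem:poset}
The poset $\cN(Z)$ is $(\ind Z-2)$-connected. For $m\ge1$, the poset $\cN^\circ(V_m)$ is
$(m-3)$-connected, and so is the poset of proper nonzero subobjects of $\bk^m$ in $\VIC^\U(\bk)$.
\end{lemma}

\begin{proof}
We induct on the dimension. Let $m=\ind Z$. If $Z$ is nondegenerate, then either $m=0$ or
$\cN(Z)$ has a maximum. Otherwise choose a hyperplane $Z_0$ not containing $\Rad Z$, so that
$\ind Z_0=m$. Starting from the $(m-2)$-connected poset $\cN(Z_0)$, add the elements
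$B\not\subseteq Z_0$ in order of decreasing dimension. An element $B$ of rank $b$ is attached
along the join $\cN(B\cap Z_0)*\cN(B^\perp)$. The spaces $B\cap Z_0$ and $B^\perp$ have indices
$b-1$ and $m-b$, so this join is $(m-3)$-connected. Hence $(m-2)$-connectivity is preserved.

For $\cN^\circ(V_m)$, start from $\cN(Z_0)$ for any hyperplane $Z_0$. This poset is
$(m-3)$-connected. The links are now $\cN(B\cap Z_0)*\cN^\circ(B^\perp)$, and they are
$(m-4)$-connected. This proves the second claim.

Links in $\cN^\circ(V_m)$ are joins of smaller posets of the same kind, so $\cN^\circ(V_m)$ is
Cohen--Macaulay of dimension $m-2$. Adding orientations gives a complete join complex over it.
Such a complex is again $(m-3)$-connected \cite[Proposition 3.5]{HW}.
\end{proof}

\begin{proposition}\label{prop:homology}
Let $i\ge0$.
\begin{enumerate}
\item If $M$ is filtered of type $(w,\gamma)$, then $t_i(M)\le i+\gamma$.
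\item For any module $M$ we have $t_i(M)\le i+\deg M$. This also holds for $\VIC^\U$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) we may take $M=I(X,E)$. Then \eqref{eq:bar} splits as a sum over the copies $X'$ of $X$
in $V_n$. Passing to orthogonal complements identifies the $i$th homology of a summand with
$\widetilde H_{i-1}(\cN(X'^\perp);E)$. By Lemma~\ref{lem:poset} this vanishes for $n>i+g(X)$.

For (2) we may assume that $M$ is concentrated in a single degree $a$. For $n>a$, the group
$H_i(M)_n$ is a sum of groups $\widetilde H_{i-2}(\cN^\circ(V_{n-a});M_a)$, or of their oriented
versions. These vanish for $n>i+a$.
\end{proof}

\subsection{A shift theorem}

Let $H=\langle e,f\rangle$ be a plane with $\omega(e,f)=1$. In the $\VIC$ case $e$ may have
either parity. Let $U(V)$ be the $p$-group of automorphisms of $V\oplus H$ that fix $e$ and act
trivially on $e^\perp/e\cong V$. Its elements are given by
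\[e\mapsto e,\qquad v\mapsto v+\omega(u,v)e,\qquad f\mapsto f+u+ce,\]
with $u\in V$ and $c\in\bk$. In the $\VIC$ case, $u$ has the parity of $f$ and $c=0$. Define
\[(\Sigma M)(V)=M(V\oplus H)_{U(V)}.\]
The functor $\Sigma$ is exact because $p$ is invertible in $R$. The inclusion
$\iota\colon V\to V\oplus H$ induces a natural map $\eta\colon M\to\Sigma M$. Put
$\Delta M=\coker\eta$.

\begin{lemma}\label{lem:shiftstd}
We have $\Sigma I(X,E)=I(X,E)\oplus I'$, where $\eta$ is the inclusion of the first summand and
$I'$ has type $(\dim X-1,g(X))$. The projection to $I(X,E)$ sends an embedding
$\phi\colon X\to V\oplus H$ to its $V$-component if that component is injective and
$\phi(X)\subseteq e^\perp$. It sends all other embeddings to zero.
\end{lemma}

\begin{proof}
Write $\phi(x)=v(x)+a(x)e+b(x)f$. Put $X_1=\ker b$ and $X_0=\phi^{-1}\langle e\rangle$, so that
$X_0\subseteq\Rad X_1$. The triple $(b,X_0,a|_{X_0})$ and the induced embedding
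$\bar\phi\colon X_1/X_0\to V$ depend only on the $U(V)$-orbit of $\phi$. We claim that they
determine the orbit, and that for a given triple every $\bar\phi$ occurs.

If $b=0$, then $U(V)$ fixes $v$ and changes $a$ by an arbitrary functional vanishing on $X_0$.
The claim follows in this case. If $b\ne0$, fix $x_0$ with $b(x_0)=1$. Each orbit contains exactly
one $\phi$ with $\phi(x_0)=f$. For this $\phi$ we must have $a(x)=\omega(x,x_0)$ on $X_1$. The
restriction $v|_{X_1}$ can be any form-preserving map on whose kernel $a$ is injective. This
proves the claim.

Therefore $\Sigma P_X=\bigoplus P_{X_1/X_0}$, summed over a set of triples that does not depend on
$V$. The group $\Aut X$ permutes the summands. After tensoring with $E$, each orbit of triples
contributes a standard module on $X_1/X_0$. The triple with $b=0$ and $X_0=0$ contributes
$I(X,E)$. For the others, $\dim X_1/X_0<\dim X$ and $g(X_1/X_0)\le g(X_1)\le g(X)$.
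\end{proof}

\begin{lemma}\label{lem:kernel}
If $M$ has weight $\le w$ and $x\in M_m$ satisfies $\eta(x)=0$, then $x$ maps to zero in
$M_{m+w+1}$.
\end{lemma}

\begin{proof}
Let $V=V_m$. Averaging over $U(V)$ gives
$\sum_{\lambda\in\Hom(V,\langle e\rangle)}(\iota+\lambda)_*x=0$. Let $Y\subseteq V_{w+1}$ be
isotropic of dimension $w+1$, with the parity of $e$. Consider the function
\[\Theta\colon\Hom(V,Y)\to M(V\oplus V_{w+1}),\qquad\Theta(\mu)=(\iota+\mu)_*x.\]
For $0\ne y\in Y$, let $\epsilon_y$ be the operator that averages a function over translations by
$\Hom(V,\langle y\rangle)$. By Witt's theorem, $\iota+\mu$ extends to an embedding of $V\oplus H$
that sends $e$ to $y$. Hence $\epsilon_y\Theta=0$, and so $\Theta=\prod_y(1-\epsilon_y)\Theta$.

Since $M$ has weight $\le w$, the function $\Theta$ is a sum of functions that each factor through
$\Hom(X',Y)$ for some $X'\subseteq V$ of dimension $\le w$. A character of $\Hom(X',Y)$
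corresponds to a linear map $Y\to X'$. This map kills some $y\neq0$, and then the character is
trivial on $\Hom(X',\langle y\rangle)$. So $\prod_y(1-\epsilon_y)$ is zero in the group ring
$\Z[1/p][\Hom(X',Y)]$. Thus $\Theta=0$, and in particular $\Theta(0)=0$.
\end{proof}

Define an exact functor $L$ by
\[LM=\operatorname{colim}\big(M\xrightarrow{\eta}\Sigma M\xrightarrow{\eta}\Sigma\Sigma M\to\cdots\big).\]
In the $\VIC$ case we alternate the parity of $e$ from one step to the next. Let
$H_j=\langle e_j,f_j\rangle$ denote the planes that are adjoined. By Lemma~\ref{lem:shiftstd},
$LI(X,E)=I(X,E)\oplus I'$ with $I'$ of type $(\dim X-1,g(X))$. The projection to $I(X,E)$ sends an
embedding $X\to V\oplus\bigoplus H_j$ to its $V$-component if that component is injective and all
$f_j$-coordinates vanish. It sends all other embeddings to zero.

\begin{theorem}\label{thm:shift}
If $M$ is a subquotient of a module of type $(w,\gamma)$, then $L^{w+1}M$ is filtered of type
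$(w,\gamma)$.
\end{theorem}

\begin{proof}
We induct on $w$, starting from $w=-1$, where $M=0$. Let $I$ have type $(w,\gamma)$. Collect its
summands with $\dim X=w$ into $I^{\rm top}=\bigoplus_XI(X,E_X)$, with one term for each
isomorphism class of $X$. Then $LI=I^{\rm top}\oplus I'$ with $I'$ of type $(w-1,\gamma)$. Let
$\pi\colon LI\to I^{\rm top}$ be the projection.

An element $x\in I(V)$ has a component $x_{X'}$ for each $w$-dimensional subspace
$X'\subseteq V$. For a submodule $N\subseteq I$, let $E_X^N\subseteq E_X$ be spanned by those
$\varepsilon$ for which some $\phi\otimes\varepsilon$ is a component of an element of $N$. We
claim that
\begin{equation}\label{eq:top}
\pi(LN)=\bigoplus\nolimits_XI(X,E_X^N).
\end{equation}

The inclusion $\subseteq$ follows from naturality in $E_X$. For the converse, take $x\in N(V)$, a
$w$-dimensional subspace $X'\subseteq V$, and any embedding $\phi'\colon X'\to V'$ with $V'$
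nondegenerate. We must show that $\phi'_*(x_{X'})\in\pi(LN)(V')$. Extend $\phi'$ to a linear map
$v\colon V\to V'$, and put $\beta=\omega-v^*\omega$. Extend a basis $x_1,\dots,x_w$ of $X'$ to a
basis $x_1,\dots,x_s$ of $V$. After renumbering the planes, we may assume that $f_j$ has the
parity of $x_j$ for $w<j\le s$. Define
\[\theta(x_i)=v(x_i)+f_i+\sum_{j>\max(i,w)}\beta(x_i,x_j)e_j,\]
where the term $f_i$ is omitted for $i\le w$. Since $\beta$ vanishes on $X'\times X'$, the map
$\theta$ preserves the form, so it is an embedding. The vectors on which all $f_j$-coordinates of
$\theta$ vanish are exactly those of $X'$. Hence $\pi(\theta_*x)=\phi'_*(x_{X'})$, which proves
\eqref{eq:top}.

Now let $M=N_1/N_2$ with $N_2\subseteq N_1\subseteq I$. By \eqref{eq:top} there is an exact
sequence
\[0\to\frac{LN_1\cap I'}{LN_2\cap I'}\to LM\to\bigoplus_XI\big(X,E_X^{N_1}/E_X^{N_2}\big)\to0.\]
Apply $L^w$. The left term becomes filtered of type $(w-1,\gamma)$ by induction, and the right
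term still has type $(w,\gamma)$.
\end{proof}

\subsection{Bounding syzygies}

Suppose that $M$ is a quotient of a module of type $(w,\gamma)$. Define $T$ and $Q$ by the exact
sequence
\[0\to T\to M\to L^{w+1}M\to Q\to0.\]
By Lemmas~\ref{lem:shiftstd} and~\ref{lem:kernel}, the module $T$ is torsion and $Q$ is a quotient
of a module of type $(w-1,\gamma)$. Theorem~\ref{thm:shift} and Proposition~\ref{prop:homology}
give
\begin{equation}\label{eq:reg}
\reg M\le\max(\deg T,\ \gamma,\ \reg Q+1).
\end{equation}
If $w=0$, then $Q=0$ and $LM$ is filtered by induced modules, so $\reg M\le\deg T$.

It remains to bound the torsion. In characteristic zero we do this by refining the stability
degree argument of \cite{MW}.

\begin{lemma}\label{lem:torsion}
Suppose that $R$ contains $\Q$. Let $M=F/N$ have weight $\le w$, where $F$ is filtered of some
type and $N$ is generated in degree $\le r$. Then $M_n\to M_{n+1}$ is injective for $n\ge r+w$.
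\end{lemma}

\begin{proof}
We may take $R=\Q$. Suppose that the kernel $K$ is nonzero. Each irreducible constituent of $K$
occurs in some $\Q[\Emb(X,V_n)]$ with $\dim X\le w$. So there is a subspace $X\subseteq V_n$ of
dimension $\le w$ whose pointwise stabilizer $G_n(X)$ satisfies $K_{G_n(X)}\ne0$. For $m=n,n+1$,
consider the exact functors $\Psi_m(M)=(M_m)_{G_m(X)}$. It suffices to show that
$\Psi_n(M)\to\Psi_{n+1}(M)$ is injective.

The space $\Psi_m(P_Z)$ has a basis given by the $G_m(X)$-orbits of embeddings
$\phi\colon Z\to V_m$. By Witt's theorem, an orbit is determined by the isomorphism class of
$X+\phi(Z)$ together with its maps from $X$ and $Z$. Hence $\Psi_n(P_Z)\to\Psi_{n+1}(P_Z)$ is
injective. Standard modules are summands of direct sums of modules $P_Z$, so
$\Psi_n(F)\to\Psi_{n+1}(F)$ is injective too.

If $Z$ is nondegenerate of rank $\le r$, then $X+\phi(Z)$ is the orthogonal sum of $\phi(Z)$ and a
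space of dimension $\le w$. It therefore embeds in $V_n$, compatibly with $X$, and so
$\Psi_n(P_Z)\to\Psi_{n+1}(P_Z)$ is surjective. It follows that $\Psi_n(N)\to\Psi_{n+1}(N)$ is
surjective. The snake lemma completes the proof.
\end{proof}

\begin{proposition}\label{prop:char0}
Suppose that $R$ contains $\Q$. Let $M$ be a quotient of a module of type $(w,\gamma)$. Assume
that $M=F/N$, where $F$ is filtered of some type and $N$ is generated in degree $\le r$, with
$r\ge\gamma$. Then $\reg M\le r+w-1$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:torsion} gives $\deg T\le r+w-1$, which settles the case $w=0$. Let $w\ge1$. The
module $Q$ is the quotient of the filtered module $L^{w+1}M$ by a submodule generated in degree
$\le\gamma$. By induction on $w$, we have $\reg Q\le\gamma+w-2$. Now apply \eqref{eq:reg}.
\end{proof}

For general $R$ we adapt the induction in \cite[Section 3]{GL}.

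\begin{proposition}\label{prop:modular}
Let $M$ be a quotient of a module $F$ of type $(w,\gamma)$, and suppose that $t_1(M)\le r$ with
$r>\gamma$. Then $\reg M\le r+c(w)$, where $c(w)=w(w+5)/2$.
\end{proposition}

\begin{proof}
We induct on $w$, starting from $w=-1$. Note that $c(-1)=-2$ and $c(w)=c(w-1)+w+2$. The kernel $N$
of $F\to M$ is generated in degree $\le r$. By Lemma~\ref{lem:shiftstd}, so is $\Delta N$. Let $K$
be the kernel of $\eta\colon M\to\Sigma M$. The snake lemma gives an exact sequence
\[0\to K\to\Delta N\to\Delta F\to\Delta M\to0,\]
in which $\Delta F$ has type $(w-1,\gamma)$. Thus $t_1(\Delta F)\le\gamma+1\le r$ and
$t_1(\Delta M)\le r$. By induction,
\[t_0(K)\le\max\big(t_0(\Delta N),\,t_1(\Delta F),\,t_2(\Delta M)\big)\le r+c(w-1)+2.\]
Lemma~\ref{lem:kernel} now gives $\deg K\le t_0(K)+w\le r+c(w)$. The last nonzero image of a
torsion element lies in $K$, so $\deg T\le r+c(w)$.

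Finally, $t_1(Q)\le\max(t_1(L^{w+1}M),t_0(M))\le r$. So $\reg Q\le r+c(w-1)$ by induction, and the
result follows from \eqref{eq:reg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We first reduce to the case $d<r$, by an argument that is standard for $\mathsf{FI}$-modules
\cite{LY}. It applies to all the categories in the theorem.

We claim that a module $N$ with $t_0(N)<\infty$ and $H_1(N)=0$ has no higher homology. Let $N'$ be
the submodule generated by the lowest nonzero degree. Then $H_0(N')\to H_0(N)$ is injective, so
$H_1(N/N')=0$. By induction on the number of degrees in which $H_0$ is nonzero, $N/N'$ has no
higher homology. Hence $H_1(N')=0$. As $N'$ is generated in a single degree, it is induced. The
claim follows.

Let $M'\subseteq M$ be generated by the degrees $<r$. As above, $H_1(M/M')$ is a quotient of
$H_1(M)$, so it vanishes in degrees $>r$. By \eqref{eq:bar} it also vanishes in degrees $\le r$.
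The claim then gives $H_i(M')\cong H_i(M)$ for $i\ge1$. So we may assume $d<r$.

Now $M$ has a presentation $F_1\to F_0$ by sums of representable modules, generated in degrees
$\le r$ and $\le d$ respectively. For $\SI$ and $\VIC$, apply Propositions~\ref{prop:char0}
and~\ref{prop:modular} with $(w,\gamma)=(2d,d)$.

For $\VIC^\U$, let $\rho$ be the asserted bound on $\reg M$. The same presentation defines a
$\VIC$-module $\widetilde M$, and $\reg\widetilde M\le\rho$. Since $d\le\rho$, the module
$\widetilde M$ has a resolution by sums of representables whose $j$th term is generated in degree
$\le j+\rho$. Restrict this resolution to $\VIC^\U$. The restriction of the $\VIC$-module
represented by $\bk^m$ contains the $\VIC^\U$-module represented by $\bk^m$, with quotient
concentrated in degree $m$. By Proposition~\ref{prop:homology}(2), this restriction has
$t_j\le j+m$. Hence the restriction of $\widetilde M$ has $t_i\le i+\rho$.

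The natural map $M\to\widetilde M$ has kernel of degree $\le r$ and cokernel of degree $\le d$.
Therefore $\reg M\le\max(r,\rho,d+1)$, which equals $\rho$ if $d\ge1$. If $d=0$, then all
automorphisms act trivially on $F_0$, and $M\to\widetilde M$ is an isomorphism.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Write $M$ as a quotient of a sum of standard modules with $\dim X\le w$. The summands with
$g(X)>r$ vanish in degrees $\le r$, so they may be discarded. The upper bound then follows from
Proposition~\ref{prop:char0}.

For the examples, let $\Cat=\VIC(\bk)$, $q=|\bk|$ and $r>w\ge1$. Let $S_m$ be the module whose
value on $\bk^n$ is the $\Q$-span of the $m$-dimensional subspaces. It is the standard module
$I(X,\Q)$ with $X=X^+$ of dimension $m$, and so $g(X)=m$. Sending a subspace to the sum of its
$w$-dimensional subspaces defines an exact sequence
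\[0\to Z\to S_r\to S_w\to M\to0.\]
The module $M$ has weight $\le w$, is generated in degree $w$, and has $t_1(M)\le r$.

Kantor \cite{Kan} proved that the incidence matrix between the $w$-dimensional and
$r$-dimensional subspaces of $\bk^n$ has full rank over $\Q$. So the first nonzero degree of $Z$
is $s=r+w+1$. By \eqref{eq:bar}, $H_j(Z)$ vanishes in degrees $<s+j$. In degrees $\ge s+j$ it is
isomorphic to $H_{j+2}(M)$, by Proposition~\ref{prop:homology}(1). The upper bound for $M$ then
shows that $H_j(Z)$ is concentrated in degree $s+j$.

It remains to show that $H_j(Z)\neq0$ for all $j$. If not, the minimal projective resolution of
$Z$ is finite. Its last term is induced from a single degree $m\ge s$, so its dimension in degree
$n$ grows like $q^{2mn}$. This term embeds either in a module induced from a finite-dimensional
representation in degree $m-1$, or in $S_r$. Both grow more slowly, which is a contradiction.

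For $w=0$, let $Z$ be the part of $P_0$ in degrees $\ge r$, and let $M=P_0/Z$. The same growth
argument gives $t_i(M)=i+r-1$, for both $\VIC$ and $\SI$.
\end{proof}

\section{Representation stability results}\label{sec:aut}

In this section homology has complex coefficients unless others are shown. For a finite abelian
group $A$, let $W_n=\CC[\Hom(F_n,A)]$. We first show that $H_i(\Aut(F_n);W_n)$ vanishes stably for
$i\geq 1$, and then bound the stable range.

\subsection{Stable vanishing}

Write $F_{n+1}=F_n*\langle z\rangle$. For $a\in A$, extending homomorphisms by $z\mapsto a$
defines
\[\sigma_a\colon H_*(\Aut(F_n);W_n)\to H_*(\Aut(F_{n+1});W_{n+1}).\]
These operators commute, because conjugation by a transposition of two generators acts trivially on
homology.

The character group of $\Hom(F_n,A)$ is $H_1(F_n;\widehat A)$, where $\widehat A$ is the character
group of $A$. So $W_n$ has a second basis permuted by $\Aut(F_n)$, consisting of the vectors
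\[f_u=\sum_\chi\langle u,\chi\rangle\chi,\qquad u\in H_1(F_n;\widehat A).\]
For $c\in\widehat A$, the operator $\tau_c=\sum_a\langle c,a\rangle\sigma_a$ is induced by
$f_u\mapsto f_{u+cz}$. Let $W_n'$ be the span of the $f_u$ with $u\ne0$.

\begin{lemma}\label{lem:sigma}
Let $y\in H_i(\Aut(F_m);W_m)$ come from the span of the surjections $F_m\to A$. Then
$(\sigma_a-\sigma_0)^{i+1}y=0$ for all $a\in A$.
\end{lemma}

\begin{proof}
By Shapiro's lemma, we may assume that $y$ comes from $H_i(\Gamma)$, where $\Gamma$ is the
stabilizer of a surjection $\chi$. Let $k=i+1$, and let $z_1,\dots,z_k$ be the new generators. The
automorphisms $z_j\mapsto z_jg_j$ with $g_j\in F_m$ form a subgroup $D\cong F_m^k$ of
$\Aut(F_{m+k})$, and $\Gamma$ normalizes $D$.

Let $J\subseteq\CC[A]$ be the augmentation ideal. The class $(\sigma_a-\sigma_0)^ky$ comes from
$H_i(D\rtimes\Gamma;\chi\otimes J^{\otimes k})$. The $j$th factor of $D$ acts on the $j$th copy of
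$J$ by translation through $\chi$. Since $\chi$ is onto, $H_0(F_m;J)=0$. By the K\"unneth formula,
$H_*(D;J^{\otimes k})$ vanishes below degree $k$. The Hochschild--Serre spectral sequence
completes the proof.
\end{proof}

\begin{lemma}\label{lem:tau}
A power of $\Pi=\prod_{c\ne0}(\tau_c-\tau_0)$ annihilates $H_i(\Aut(F_m);W_m')$.
\end{lemma}

\begin{proof}
Let $\mathcal M_n$ be the connected sum of $n$ copies of $S^1\times S^2$ with an open ball
removed, based at a boundary point. We use two facts from \cite{Hat}. First, $\Aut(F_n)$ acts on
isotopy classes of sphere systems in $\mathcal M_n$, through diffeomorphisms fixing the boundary.
Second, the poset of \emph{simple} systems, those whose complementary regions are simply
connected, is contractible. A cooriented sphere $S$ has an intersection number
$u\cdot S\in\widehat A$ with each $u\in H_1(F_n;\widehat A)$.

\emph{Step 1: a spectral sequence.}
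Let $Y_n$ be the poset of pairs $(u,\mathcal S)$, where $\mathcal S$ is a nonempty sphere system
and $u\cdot S\ne0$ for all $S\in\mathcal S$. Pairs with the same $u$ are ordered by inclusion.
Attaching a new handle at the boundary gives maps $(u,\mathcal S)\mapsto(u+cz,\mathcal S)$, which
we also call $\tau_c$. Forgetting $\mathcal S$ gives a map
\[H_i^{\Aut(F_n)}(Y_n)\to H_i(\Aut(F_n);W_n')\]
that commutes with each $\tau_c$.

This map is surjective. Indeed, if $\mathcal S$ is simple and $u\ne0$, then
$\{S\in\mathcal S:u\cdot S\ne0\}$ is nonempty. This defines an equivariant map to $Y_n$ from a
disjoint union of contractible posets indexed by the nonzero $u$, and hence a splitting.

The operators $\tau_c$ act on the first quadrant spectral sequence
\[E^1_{j,h}(n)=H_h\big(\Aut(F_n);\CC[j\text{-simplices of }Y_n]\big)\Longrightarrow
H_{j+h}^{\Aut(F_n)}(Y_n),\]
and they commute on $E^1$. So it suffices to show that $\Pi^{2h+1}$ annihilates $E^1_{j,h}(m)$ for
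every $m$.

\emph{Step 2: a single orbit.}
Fix a simplex $(u,\mathcal S_0\subsetneq\dots\subsetneq\mathcal S_j)$ of $Y_m$, and coorient its
spheres. Let $\Gamma_k\subseteq\Aut(F_{m+k})$ be the subgroup fixing each sphere of $\mathcal S_j$
and its coorientation. Let $W_{(k)}\subseteq W_{m+k}$ be spanned by those $f_{u'}$ for which $u'$
has the same intersection numbers with these spheres as $u$. Put $N_k=H_h(\Gamma_k;W_{(k)})$.

There are maps $N_k\to E^1_{j,h}(m+k)$ that commute with the operators $\tau_t$ for
$t\in\widehat A$. By the transfer, the image of $N_0$ contains the summand belonging to the orbit
of our simplex. So it suffices to find $c\neq0$ such that $(\tau_c-\tau_0)^{2h+1}=0$ on
$\bigoplus_kN_k$.

Call the component of the complement of $\mathcal S_j$ that contains the base point the
\emph{base region}. Choose $S\in\mathcal S_j$ bordering it. Since $u\cdot S\ne0$, the sphere $S$
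is nonseparating. Let $x$ be a loop that runs to $S$ inside the base region, crosses $S$, and
returns without meeting $S$ again. Coorient $S$ in the direction of $x$, and put $c=u\cdot S$.

Let $B_k\subseteq C_k$ be the fundamental groups of the base region and of the complement of $S$
in $\mathcal M_{m+k}$. Then $F_{m+k}=C_k*\langle x\rangle$. Each $\gamma\in\Gamma_k$ preserves
$B_k$ and $C_k$, and satisfies $\gamma(x)=b_\gamma xb'_\gamma$ for unique elements
$b_\gamma\in B_k$ and $b'_\gamma\in C_k$.

\emph{Step 3: a second stabilization.}
The operators $\tau_t$ use the homomorphism $s\colon\Gamma_k\to\Gamma_{k+1}$ that extends $\gamma$
by $z\mapsto z$. Let $s'(\gamma)$ be the extension of $\gamma$ by
$z\mapsto b_\gamma zb_\gamma^{-1}$. It lies in $\Gamma_{k+1}$, because it differs from $s(\gamma)$
by sliding the new handle around a loop in the base region. The identity
$b_{\gamma\gamma'}=\gamma(b_{\gamma'})b_\gamma$ shows that $s'$ is a homomorphism.

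The automorphisms $s(\gamma)$ and $s'(\gamma)$ act identically on first homology. So $s'$ and the
map $f_{u'}\mapsto f_{u'+tz}$ define operators $\tau'_t\colon N_k\to N_{k+1}$. All the $\tau_t$ and
$\tau'_t$ commute with one another, since the transposition of two new generators lies in
$\Gamma_{k+2}$.

Let $\rho$ be the automorphism that fixes $C_{k+1}$ and sends $x$ to $zx$. It slides one side of
$S$ around the new handle, so $\rho\in\Gamma_{k+1}$. It commutes with every $s'(\gamma)$, since
both composites send $x$ to $b_\gamma zxb_\gamma'$. It also sends $f_{u'}$ to $f_{u'+cz}$ for
$f_{u'}\in W_{(k)}$. Therefore
\begin{equation}\label{eq:hair}
\tau_c'=\tau_0'.
\end{equation}

\emph{Step 4: comparing the stabilizations.}
We claim that $(\tau_t-\tau'_t)^l=0$ on $N_k$ for $l=h+1$. Write $\Gamma=\Gamma_k$ and $B=B_k$.
The automorphisms that conjugate $l$ new generators by elements of $B$ form a group $B^l$. This
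group is normalized by $\Gamma$ and acts trivially on the coefficients. The $2^l$ composites of
$s$ and $s'$ are sections $\Gamma\to B^l\rtimes\Gamma$, and $(\tau_t-\tau_t')^l$ factors through
their alternating sum
\[H_h(\Gamma;W_{(k)})\to H_h(B^l\rtimes\Gamma;W_{(k)}).\]

Let $\mathcal P$ be the nerve of the fundamental groupoid of the base region on two objects: the
base point $o$, and the point $o'$ where $x$ reaches $S$. The group $\Gamma$ acts on $\mathcal P$
and fixes $o$ and $o'$. The Borel construction of $\mathcal P^l$ is a classifying space for
$B^l\rtimes\Gamma$, and its $2^l$ vertices give the $2^l$ sections. So the alternating sum is
induced by the invariant cycle $(o-o')^{\otimes l}$.

This cycle lies in $\widetilde C_*(\mathcal P)^{\otimes l}$, where $\widetilde C_*$ denotes the
kernel of the augmentation. Since $\mathcal P$ is connected, this complex has no homology below
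degree $l$. Hence the hyperhomology group
$H_h(\Gamma;W_{(k)}\otimes\widetilde C_*(\mathcal P)^{\otimes l})$ is zero, and the claim follows.

By \eqref{eq:hair}, we have $\tau_c-\tau_0=(\tau_c-\tau_c')-(\tau_0-\tau_0')$. The two terms on the
right commute, and their $(h+1)$st powers vanish. Thus $(\tau_c-\tau_0)^{2h+1}=0$.
\end{proof}

\begin{proposition}\label{prop:stable}
If $i\ge1$, every class $y\in H_i(\Aut(F_m);W_m)$ is annihilated by a power of $\sigma_0$.
\end{proposition}

\begin{proof}
Decompose $W_m$ according to the image of a homomorphism. Replacing $A$ by a subgroup, we may
assume that $y$ comes from the span of the surjections. Let $\mathfrak r$ be the radical of the
annihilator of $y$ in the polynomial ring $\CC[\sigma_a:a\in A]$. By Lemma~\ref{lem:sigma}, every
$\sigma_a-\sigma_0$ lies in $\mathfrak r$. So modulo $\mathfrak r$ we have
$\tau_0\equiv|A|\sigma_0$, and $\tau_c\equiv0$ for $c\ne0$.

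Now use the decomposition $W_m=\CC f_0\oplus W_m'$. On the homology of the first summand, $\tau_0$
is the ordinary stabilization map. It is locally nilpotent because $H_i(\Aut(F_n);\Q)=0$ for
$n\gg i$ \cite{Gal}. On the homology of the second summand, $\Pi$ is nilpotent by
Lemma~\ref{lem:tau}. Hence $\tau_0\Pi\in\mathfrak r$. But
$\tau_0\Pi\equiv\pm(|A|\sigma_0)^{|A|}$, so $\sigma_0\in\mathfrak r$.
\end{proof}

\subsection{Stability for congruence subgroups}

From now on, let $G_n=\GL_n^\pm(\Z/\ell)$, $K_n=\Aut(F_n,\ell)$ and $A=(\Z/\ell)^w$. Let
$\mathcal V$ be the category of sequences $M=(M_n)$ of complex $G_n$-representations. It is
semisimple, and it is symmetric monoidal under
\[(M\circledast M')_n=\bigoplus_{a+b=n}\Ind_{G_a\times G_b}^{G_n}M_a\otimes M'_b.\]
We call $n$ the \emph{rank}. The sequence of trivial representations is a commutative algebra
$\bA$ in $\mathcal V$, and its modules are the $\VIC^\pm(\Z/\ell)$-modules.

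For an $\bA$-module $M$, put $\Phi_n(M)=M_n\otimes_{G_n}W_n$. Extension by zero gives maps
$\sigma_0\colon\Phi_n(M)\to\Phi_{n+1}(M)$. For $M_n=H_i(K_n)$, we recover $H_i(\Aut(F_n);W_n)$ with
the operator $\sigma_0$ defined above.

\begin{lemma}\label{lem:Phi}
Let $E\in\mathcal V$ be concentrated in rank $m$.
\begin{enumerate}
\item The map $\sigma_0\colon\Phi_n(\bA\circledast E)\to\Phi_{n+1}(\bA\circledast E)$ is an
isomorphism for $n>m+w$.
\item If $2m\le w$, then every irreducible constituent $\pi$ of $(\bA\circledast E)_n$ satisfies
$\pi\otimes_{G_n}W_n\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi_n(\bA\circledast E)=(E\otimes_{G_m}W_m)\otimes(W_{n-m})_{G_{n-m}}$. For $k>w$, two
homomorphisms $\Z^k\to A$ with the same image differ by an element of $\SL_k(\Z)$. So
$(W_k)_{G_k}$ has a basis indexed by the subgroups of $A$, and (1) follows.

For (2), let $V=(\Z/\ell)^n$. The representation $\pi$ occurs in $\CC[G_n/G_{n-m}]$, which is a
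summand of $\CC[V^m\times(V^*)^m]$. The Fourier transform gives $\CC[V]\cong\CC[V^*]$. So $\pi$
occurs in $\CC[(V^*)^{2m}]$, and hence in the self-dual representation $W_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(2)]
By \cite[Theorem I]{PS}, the groups $M_n=H_i(K_n)$ form a finitely generated
$\VIC^\pm(\Z/\ell)$-module. Suppose it is generated in degree $\le d$, and take $w=2d$. The spaces
$\Phi_n(M)$ are finite-dimensional, and $\sigma_0$ is surjective for large $n$ by
Lemma~\ref{lem:Phi}(1). Proposition~\ref{prop:stable} then shows that $\Phi_n(M)=0$ for large $n$.
By Lemma~\ref{lem:Phi}(2), this forces $M_n=0$.
\end{proof}

To obtain an explicit range, let $\ell=p$ be prime. We build a commutative differential graded
algebra $\bR$ in $\mathcal V$ with $H_*(\bR)_n=H_*(K_n)$.

Let $\mathcal X_n$ be the nerve of the action groupoid of $\Aut(F_n)$ on $G_n$. It is a
classifying space for $K_n$, and $G_n$ acts on it by right multiplication. The symmetric group
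$\mathfrak S_n\subseteq\Aut(F_n)$ acts on $\mathcal X_n$, by left multiplication on objects and by
conjugation on morphisms. This action commutes with $G_n$ and is trivial on homology. Put
$\bR_n=C_*(\mathcal X_n)_{\mathfrak S_n}$. Block sum and the shuffle product make $\bR$ an
algebra. It is strictly graded commutative because we have taken $\mathfrak S_n$-coinvariants.
There is an algebra map $\bR\to H_0(\bR)=\bA$.

\begin{lemma}\label{lem:cells}
There is an exact triangle $\bI\to\bR\to\bA$ of $\bR$-modules in which $\bI$ is semifree on
generators whose rank $n$ and homological degree $d$ satisfy $d\ge1$ and $n\le2d$.
\end{lemma}

\begin{proof}
We first show that $\Tor_d^{\bR}(\CC,\CC)_n$ and $\Tor_d^{\bA}(\CC,\CC)_n$ vanish for $d<n$. This
is clear for $n\le1$. For $n\ge2$, let $SP_n$ be the splitting poset of $\Aut(F_n)$. Its
$(k-2)$-simplices are the cosets of the subgroups $\Aut(F_{n_1})\times\dots\times\Aut(F_{n_k})$,
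where the $n_j$ are positive and sum to $n$. Hepworth \cite{Hep} proved that $SP_n$ is
$(n-3)$-connected. By Shapiro's lemma, the reduced bar complex of $\bR$ in rank $n$ computes
\[H_*\big(\Aut(F_n);\CC[G_n]\otimes\widetilde C_{*-2}(SP_n)\big),\]
where $\widetilde C_*$ now denotes the augmented chain complex. This vanishes below degree $n$.
The reduced bar complex of $\bA$ in rank $n$ is $\widetilde C_{*-2}$ of the poset of proper
nonzero subobjects of $\F_p^n$ in $\VIC^\pm(\F_p)$. So Lemma~\ref{lem:poset} gives the claim for
$\bA$.

Since $\mathcal V$ is semisimple and $\CC$-linear, the usual construction of minimal models
applies to commutative algebras in it. Let $\Sym(Q^\bR)$ and $\Sym(Q^\bA)$ be minimal models of
$\bR$ and $\bA$. Then $\Tor^\bR(\CC,\CC)\cong\Sym(Q^\bR[1])$, and likewise for $\bA$. So
$Q^\bR_d$ and $Q^\bA_d$ vanish in ranks $n>d+1$.

Let $\bR\circledast\Sym(E)\simeq\bA$ be a relative minimal model. The exact sequence
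$Q_d^\bA\to E_d\to Q^\bR_{d-1}$ shows that $E_d$ vanishes in ranks $n>d+1$. Since
$H_0(\bR)=\bA$, we have $E_0=E_1=0$, and $E_2$ is a quotient of $H_1(\bR)$. By Satoh \cite{Sat},
$H_1(K_3;\Q)=0$, so $E_2$ vanishes in rank $3$. Thus $E$ is supported where $d\ge2$ and
$n\le2(d-1)$. The same then holds for $\Sym^{\ge1}(E)$. Take $\bI$ to be the desuspension of
$(\bR\circledast\Sym E)/\bR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(1)]
Let $\bI^k$ be the $k$th tensor power of $\bI$ over $\bR$, with $\bI^0=\bR$. It is semifree on
generators with $d\ge k$ and $n\le2d$. We have exact triangles
\begin{equation}\label{eq:tower}
\bI^{k+1}\to\bI^k\to\bA\otimes_\bR\bI^k .
\end{equation}
The third term is a complex of $\bA$-modules. Its term in degree $d$ is a sum of modules
$\bA\circledast E$ with $E$ in ranks $\le2d$. Take $w=4i$.

Since $H_i(\bI^k)=0$ for $k>i$, the triangles \eqref{eq:tower} show that each irreducible
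constituent of $H_i(K_n)$ occurs in some $(\bA\circledast E)_n$ with $E$ in rank $\le2i$. By
Lemma~\ref{lem:Phi}(2), it therefore suffices to prove that $H_i(\Aut(F_n);W_n)=0$ for
$n\ge6i+3$.

The functors $\Phi_n$ and the map $\sigma_0$ also make sense for $\bR$-modules, using
multiplication by a vertex of $\mathcal X_1$. Let $\mathcal C_n(-)$ be the mapping cone of
$\sigma_0\colon\Phi_n(-)\to\Phi_{n+1}(-)$. It is an exact functor of $\bR$-modules. By
Lemma~\ref{lem:Phi}(1),
\[H_d\big(\mathcal C_n(\bA\otimes_\bR\bI^k)\big)=0\qquad\text{for }n>2d+w.\]
Moreover $H_d(\mathcal C_n(\bI^k))=0$ for $k>d$. Descending induction on $k$ in \eqref{eq:tower}
gives $H_d(\mathcal C_n(\bR))=0$ for $n>2d+w$.

Taking $d=i+1$, we find that
\[\sigma_0\colon H_i(\Aut(F_n);W_n)\to H_i(\Aut(F_{n+1});W_{n+1})\]
is injective for all $n>6i+2$. By Proposition~\ref{prop:stable}, these groups are therefore zero.
\end{proof}

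\end{document}
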